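# Polylogarithms and G-functions are irrational at almost all rational points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathrm{Li}_2(r)$ is irrational for all but $O((\log H)^2\log\log H)$ of the $\asymp H^2$ rational numbers $r$ of height at most $H$. More generally, $1,\mathrm{Li}_1(r),\dots,\mathrm{Li}_s(r)$ are linearly independent over $\mathbb Q$ with $O_s((\log H)^s\log\log H)$ exceptions. Every transcendental $G$-function takes irrational values at rational points, with polylogarithmically many exceptions. These results follow from a bound, polynomial in the degree and the logarithmic height, for the number of algebraic points at which a solution of a $G$-system satisfies an unexpected linear relation. The points need not be near the origin, and the height of the relation is unrestricted.

## 1. Introduction

Let $\mathrm{Li}_s(x)=\sum_{n\ge1}x^n/n^s$. One expects $1,\mathrm{Li}_1(r),\dots,\mathrm{Li}_s(r)$ to be linearly independent over $\mathbb Q$ for every rational $r\ne0,1$. For real $r>1$ we use the boundary value from the upper half-plane.

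We write $H(p/q)=\max(|p|,|q|)$ for a reduced fraction, and $h(\alpha)$ for the absolute logarithmic Weil height. All number fields are subfields of $\mathbb C$.

### 1.1. Previous results

Hata [H2] and Rhin–Viola [RV] proved that $\mathrm{Li}_2(1/q)$ is irrational for integers $q\le-5$ and $q\ge6$. Prellberg [P] added $q=-4,-3,5$. Q. Tang and S.-Q. Liu, adapting a determinant method of Fauzan, then settled all unit fractions; see the accounts in [Lai, TZ]. Tan and Zhang [TZ] proved that $\mathrm{Li}_2(\pm p/q)$ is irrational for $q>(4e^4/27)p^3$, with better bounds for small $p$.

For general $s$, Nikishin [Ni] and Hata [H1] proved linear independence at rational points very close to $0$. At the point $1/q$ their criteria require $s=O(\sqrt{\log|q|})$. The theorems of Bombieri [Bo], the Chudnovskys [CC] and André [A1] treat general $G$-functions. They require $|r|$ to be below a bound that tends to $0$ as $H(r)$ grows. Each of these results therefore covers a set of rationals of density zero.

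At an arbitrary rational point, Fischler [F] and Mistiaen [M] show that $1,\mathrm{Li}_1(r),\dots,\mathrm{Li}_s(r)$ span a space of dimension $\gg\sqrt{s/\log s}$. This does not give the irrationality of $\mathrm{Li}_s(r)$ for a specified $s\ge2$.

There are also results on sets of points. Nagata [Na] counts the points at which an entire solution vector is rational, which is a much stronger condition than a single relation. The Bombieri–Pila method and its refinements [BP, BNZ] count points at which both the argument and the value have bounded height. Baldi, Binyamini and Urbanik [BBU] use the Bombieri–André height bound to produce dense sets of algebraic points with generic behaviour in families of periods.

To my knowledge, it was not known that $\mathrm{Li}_2(r)$ is irrational for a positive proportion of rational numbers $r$.

### 1.2. Polylogarithms

**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $s,d\ge1$ be integers and let $H\ge3$. The number of rationals $r\neq0,1$ with $H(r)\le H$ for which*
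$$1,\ \mathrm{Li}_1(r),\ \dots,\ \mathrm{Li}_s(r)$$
*are linearly dependent over some number field of degree at most $d$ is at most*
$$\Big(Cd^2\big(\log H+s\log(2sd)\big)\Big)^s\,\log(2d\log H).$$

The number field may depend on $r$. Three special cases follow by substitution.

* For fixed $s$ and $d=1$, there are $O_s((\log H)^s\log\log H)$ exceptions.
* For $d=1$ and $s=\lfloor\theta\log H/\log\log H\rfloor$ with fixed $\theta>0$, there are at most $H^{\theta+o(1)}$ exceptions. Hence, for almost all integers $q$, linear independence at $1/q$ holds up to $s=(1-\varepsilon)\log q/\log\log q$.
* For fixed $s$ and $\varepsilon>0$, and almost all rational $r$, the number $\mathrm{Li}_s(r)$ is not algebraic of degree at most $H(r)^{1/s-\varepsilon}$.

### 1.3. The general theorem

Let $K$ be a number field, $m\ge1$, and $A\in M_{m+1}(K(x))$. Consider a differential system and its adjoint:
$$f'=Af,\qquad u'=-A^{t}u. \tag{1}$$
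For any two solutions, $u\cdot f=\sum_{i=0}^m u_if_i$ is constant.

Fix a nonconstant $Q\in\mathbb Z[x]$ such that $QA$ has polynomial entries, and let $S$ be its set of zeros. Define polynomial matrices by $B_0=I$ and
$$(k+1)B_{k+1}=QB_k'-kQ'B_k-B_k\,QA^t. \tag{2}$$
Then every solution of the adjoint system satisfies $Q^ku^{(k)}/k!=B_ku$.

We call (1) a **$G$-system** if it satisfies Galochkin's condition: the least common denominator $q_k\in\mathbb Z_{>0}$ of the coefficients of $B_0,\dots,B_k$ grows at most exponentially in $k$. We use the following standard facts; see [A1, Ch. IV–VI], [A2, §3] and [DGS].

* **(G1)** Galochkin's condition is preserved by adjoints, direct sums and symmetric powers.
* **(G2)** A $G$-system has only regular singularities, including at $\infty$ (Bombieri, André, Katz).
* **(G3)** Suppose a system has a solution whose components are $G$-functions linearly independent over $\mathbb C(x)$. Then it is a $G$-system (Chudnovsky). This applies to the minimal equation of any $G$-function.

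Theorem 1 does not depend on these facts, since for polylogarithms we check what is needed directly.

A **cut plane** $\Omega$ is the complement in $\mathbb C$ of disjoint parallel closed half-lines, one issuing from each point of $S$. Let $f$ be any solution of $f'=Af$ on $\Omega$. Its initial conditions may be arbitrary complex numbers.

A vector $\lambda\in\mathbb C^{m+1}$ is a **functional relation at $\alpha$** if $\lambda=a(\alpha)$ for some vector $a$ of algebraic functions, holomorphic near $\alpha$, such that $a\cdot f=0$ identically. Here "algebraic" means algebraic over $\mathbb C(x)$.

The point $\alpha$ is **$d$-exceptional** if there are a number field $E\supseteq K(\alpha)$ with $[E:\mathbb Q]\le d$ and a vector $\lambda\in E^{m+1}$ such that $\lambda\cdot f(\alpha)=0$ and $\lambda$ is not a functional relation at $\alpha$.

**Theorem 2.** *Let $f$ be a solution of a $G$-system of rank $m+1$ on a cut plane $\Omega$. For $d,h\ge1$, the number of $d$-exceptional points $\alpha\in\Omega$ with $h(\alpha)\le h$ is at most*
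$$C\,\big(d^2(h+\log 2d)\big)^m\log(2dh), \tag{3}$$
*where $C$ depends only on the system and on $\Omega$.*

The exponent of $h$ is within $1$ of the best possible. To see this, take distinct primes $p_1,\dots,p_{m-1}$ and
$$f=(1,\log p_1,\dots,\log p_{m-1},\log x).$$
This solves the $G$-system $f_i'=0$ for $i<m$, $f_m'=f_0/x$. Every point $\prod p_i^{n_i}$ with $n_i\in\mathbb Z$ is $1$-exceptional, and $\gg h^{m-1}$ of these points have height at most $h$. In particular, finiteness is false in this generality.

**Corollary 3.** *Let $F_1,\dots,F_k$ be among the components of $f$, and suppose they are linearly independent over the algebraic functions. Consider the algebraic points $\alpha\in\Omega$ with $h(\alpha)\le h$ at which $F_1(\alpha),\dots,F_k(\alpha)$ are linearly dependent over a number field of degree at most $d$ containing $\alpha$. Their number satisfies a bound of the form (3), with $C$ now also depending on $f$.*

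*In particular, let $F$ be a branch on a cut plane of a transcendental $G$-function whose minimal differential equation has order $\mu$. Then, for $H\geq 3$,*
$$\#\{r\in\mathbb Q\cap\Omega:\ H(r)\le H,\ F(r)\in\mathbb Q\}\ll_F(\log H)^\mu\log\log H.$$

Applying Theorem 2 to symmetric powers controls polynomial relations of any fixed degree. Since the initial conditions are arbitrary, it also applies to full period matrices. As an example, let
$$\mathbf K(x)=\int_0^{\pi/2}\frac{d\vartheta}{\sqrt{1-x\sin^2\vartheta}},\qquad \mathbf E(x)=\int_0^{\pi/2}\sqrt{1-x\sin^2\vartheta}\,d\vartheta .$$
Grothendieck's period conjecture predicts that $\mathbf K(r),\mathbf E(r),\mathbf K(1-r),\mathbf E(1-r)$ are algebraically independent when the associated elliptic curve has no complex multiplication.

**Corollary 4.** *For each $\delta\ge1$ there is a constant $C$ with the following property. Let $H\ge3$. For all but $C(\log H)^C$ rationals $r\in(0,1)$ of height at most $H$, these four numbers satisfy no nonzero polynomial relation over $\mathbb Q$ of degree at most $\delta$.*

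These are counting theorems. They do not decide the irrationality of a prescribed value, and they do not prove transcendence.

### 1.4. The method

A relation $\lambda\cdot f(\alpha)=0$ extends to a solution $u$ of the adjoint system with $u(\alpha)=\lambda$. This solution has algebraic Taylor coefficients at $\alpha$, whatever the nature of $f(\alpha)$.

All the solutions obtained in this way lie in the hyperplane $u\cdot f=0$. A hyperplane section reduces the dimension of the space of forms of degree $D$ by a factor of at least $D/m$. We can therefore construct a polynomial $P(x,Y)$ that is very small along all these solutions at once. Liouville's inequality forces it to vanish to high order at every exceptional point, and a zero estimate bounds the number of points.

We keep the degree $D$ in $Y$ fixed and let the degree in $x$ tend to infinity. This is why the heights of the relations disappear from the result.

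The overall scheme is that of the Schneider–Lang theorem. The auxiliary polynomial is constructed in the style of Waldschmidt [W]. The denominator bound for symmetric powers is classical (see [A1]). The zero estimate is a Wronskian argument of the kind used in [BB].

## 2. A local bound

For a polynomial over $K$, let $\|\cdot\|$ be the maximum, over the embeddings of $K$ in $\mathbb C$, of the sum of the absolute values of its coefficients. Write $Y=(Y_0,\dots,Y_m)$.

By (2) and Galochkin's condition, we can fix $\kappa,\gamma\ge1$ and positive integers $1=q_0\mid q_1\mid q_2\mid\cdots$ such that $q_kB_k$ has coefficients in $\mathcal O_K$ and, for all $k$ and $i$,
$$\deg Q\le\kappa,\quad \|Q\|\le e^\gamma,\quad \deg B_k\le\kappa k,\quad \|(B_kY)_i\|\le e^{\gamma k},\quad q_k\le e^{\gamma k}. \tag{4}$$
The proof uses only these properties and the regularity of the singularities.

Let $X=\mathbb C\setminus S$, and let $x:\widetilde X\to X$ be the universal cover. We regard all solutions as functions on $\widetilde X$. The definition of an exceptional point applies unchanged there.

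A **chart** is a holomorphic map $\psi$ from a neighbourhood of the closed unit disc to $\widetilde X$. We put $\varphi=x\circ\psi$ and call $\psi(\{|t|\le1/4\})$ the **core** of the chart.

**Proposition 5.** *Let $d,h,L\ge1$ and put $D=\lceil128\,md^2L\rceil$. Suppose that*
$$L\ge(1+\kappa)h+\gamma(2+\log D)+3. \tag{5}$$
*Let $\psi$ be a chart with*
$$|\varphi(t)|\le e^{dL},\qquad|\varphi'(t)|\ge e^{-dL}\qquad(|t|\le1). \tag{6}$$
*Let $(z_j)_{j\in\Sigma}$ be a finite family of $d$-exceptional points in its core. Suppose the projections $\alpha_j=x(z_j)$ are distinct and have height at most $h$. Then*
$$|\Sigma|\le\binom{D+m}{m}\le(350\,d^2L)^m .$$

The second inequality follows from $\binom{D+m}m\le(e(D+m)/m)^m$, $(D+m)/m\le128d^2L+2$ and $L\ge3$. The rest of this section proves the first.

Write $z_j=\psi(t_j)$ with $|t_j|\le1/4$. Choose a field $E_j$ and a relation $\lambda_j\in E_j^{m+1}$ witnessing that $z_j$ is exceptional. Then $\lambda_j\ne0$. Let $u_j$ be the solution of the adjoint system with $u_j(z_j)=\lambda_j$. Since $u_j\cdot f$ is constant,
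$$u_j\cdot f=0\quad\text{on }\widetilde X. \tag{7}$$

Let $\mathcal M$ be the field of meromorphic functions on $\widetilde X$. Let $\mathbf k$ be the algebraic closure of $\mathbb C(x)$ in $\mathcal M$. Since the characteristic is zero, $\mathcal M/\mathbf k$ is a regular extension. Hence $\mathcal M$ is linearly disjoint from every algebraic extension of $\mathbf k$, and
$$\mathcal R=\mathcal M\otimes_{\mathbf k}\mathcal M$$
is an integral domain [La, Ch. VIII, §4].

A subscript $D$ on a graded ring denotes its homogeneous part of degree $D$ in $Y$. For $P\in\mathcal M[Y]$, we write $P(u_j)\in\mathcal M$ for the result of substituting $Y=u_j$.

### 2.1. The drop in rank

**Lemma 6.** *For every nonempty $J\subseteq\Sigma$ there are a nonempty set $\mathcal B$ of monomials of degree $D$ in $Y$ and a nonempty subset $J_0\subseteq J$ with the following properties.*

1. *No nonzero $\mathbb C(x)$-linear combination of $\mathcal B$ vanishes at all the $u_j$, $j\in J$.*
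2. *There are constants $c_{ji}\in\mathbb C$ such that $P(u_j)=\sum_{i\in J_0}c_{ji}P(u_i)$ for all $j\in J$ and all $P\in\mathcal M[Y]_D$.*
3. *$|J_0|\le\dfrac{m}{D+m}\,|\mathcal B|$.*

*Proof.* **Step 1.** We show that $\theta_j=\sum_i f_i\otimes u_{j,i}\in\mathcal R$ is nonzero.

Put $N=\{a\in\mathbf k^{m+1}:a\cdot f=0\}$. Write $u_j=\sum_\nu g_\nu a_\nu$, where $a_\nu\in\mathbf k^{m+1}$ and the $g_\nu\in\mathcal M$ are linearly independent over $\mathbf k$. Then
$$\theta_j=\sum_\nu(a_\nu\cdot f)\otimes g_\nu .$$
Suppose $\theta_j=0$. Then every $a_\nu$ lies in $N$, so $u_j$ lies in the $\mathcal M$-span of $N$.

Let $\mathfrak o\subset\mathbf k$ be the ring of elements holomorphic at $z_j$. It is a discrete valuation ring with residue field $\mathbb C$. The submodule $N\cap\mathfrak o^{m+1}$ is saturated, hence a direct summand of $\mathfrak o^{m+1}$. So $N$ has a basis $(b_\nu)$ that is holomorphic at $z_j$ and has linearly independent values there.

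Write $u_j=\sum\beta_\nu b_\nu$ with $\beta_\nu\in\mathcal M$. By Cramer's rule the $\beta_\nu$ are holomorphic at $z_j$. The vector $\sum\beta_\nu(z_j)b_\nu$ belongs to $N$ and takes the value $\lambda_j$ at $z_j$. Thus $\lambda_j$ is functional, a contradiction.

**Step 2.** Let $I\subset\mathbf k[Y]$ be the homogeneous ideal generated by the forms that vanish at all the $u_j$, $j\in J$. Put $\mathcal A=\mathbf k[Y]/I$ and $\eta_l=\dim_{\mathbf k}\mathcal A_l$.

Evaluation at the $u_j$ embeds each $\mathcal A_l$ in $\mathcal M^J$. Tensoring over $\mathbf k$ gives injections
$$\mathcal M\otimes_{\mathbf k}\mathcal A_l\hookrightarrow\mathcal R^J,$$
which are compatible with multiplication. The linear form $\ell=\sum f_iY_i$ maps to $(\theta_j)_{j\in J}$. Since $\mathcal R$ is a domain and every $\theta_j$ is nonzero, the map
$$\ell:\ \mathcal M\otimes\mathcal A_{D-1}\longrightarrow\mathcal M\otimes\mathcal A_D$$
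is injective. Its cokernel has dimension $\eta_D-\eta_{D-1}$ over $\mathcal M$.

The $\mathcal M$-linear functionals $\mathrm{ev}_j:P\mapsto P(u_j)$ on $\mathcal M[Y]_D$, for $j\in J$, vanish on $I_D$. By (7) they also vanish on the multiples of $\ell$. They therefore factor through this cokernel, and their rank over $\mathcal M$ is at most $\eta_D-\eta_{D-1}$.

**Step 3.** Let $\Phi$ be a fundamental matrix of the adjoint system, and write $u_j=\Phi c_j$ with $c_j\in\mathbb C^{m+1}$. The automorphism $P(Y)\mapsto P(\Phi Y)$ of $\mathcal M[Y]_D$ identifies $\mathrm{ev}_j$ with evaluation at the constant vector $c_j$.

A constant matrix has the same rank over $\mathbb C$ as over $\mathcal M$. Hence the $\mathbb C$-span of the $\mathrm{ev}_j$ has dimension at most $\eta_D-\eta_{D-1}$. Let $J_0$ index a basis of this span. This gives property 2.

**Step 4.** Fix a monomial order. Let $\mathcal B_l$ be the set of monomials of degree $l$ that are not leading monomials of elements of $I$. By Macaulay's basis theorem, $\mathcal B_l$ is a basis of $\mathcal A_l$. So $\mathcal B=\mathcal B_D$ has property 1. Both $\mathcal B$ and $J_0$ are nonempty because $u_j\neq0$.

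If $Y^\mu\in\mathcal B_D$ and $\mu_i\ge1$, then $Y^\mu/Y_i\in\mathcal B_{D-1}$. Therefore
$$D\eta_D=\sum_{Y^\mu\in\mathcal B_D}\sum_{i=0}^m\mu_i\le\sum_{Y^\nu\in\mathcal B_{D-1}}\sum_{i=0}^m(\nu_i+1)=(D+m)\eta_{D-1}.$$
It follows that $|J_0|\le\eta_D-\eta_{D-1}\le m\eta_D/(D+m)$, which is property 3. ∎

### 2.2. The auxiliary polynomial

Fix $J,\mathcal B,J_0$ as in Lemma 6. Let $n$ be a large integer and put
$$\Lambda=dLn.$$
In Lemmas 7 and 8 only $n$ varies. The terms $o(n)$ and $O(\cdot)$, and the meaning of "large", may depend on all the other data, including the relations $\lambda_j$.

**Lemma 7.** *For large $n$ there is a nonzero polynomial*
$$P=\sum_{Y^\mu\in\mathcal B}p_\mu(x)Y^\mu,\qquad p_\mu\in\mathbb Z[x],\quad \deg p_\mu\le n,$$
*whose coefficients have absolute value at most $e^{Ln}$, such that*
$$|P(u_j)(\psi(t))|\le e^{-5\Lambda+o(n)}\qquad(j\in J,\ |t|\le1/e).$$

*Proof.* Put $a=|\mathcal B|$ and $b=|J_0|$. Consider all polynomials of the stated shape with integer coefficients in $[0,e^{Ln}]$. There are more than $\exp(aLn^2)$ of them.

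For each such polynomial and each $i\in J_0$, put $g_i=P(u_i)\circ\psi$. By (6),
$$|g_i(t)|\le e^{Ln+\Lambda+o(n)}\le e^{3\Lambda}\qquad(|t|\le1).$$
So every Taylor coefficient of $g_i$ at $0$ has modulus at most $e^{3\Lambda}$.

Put $M=\lceil8\Lambda\rceil$. The real and imaginary parts of the first $M$ coefficients of the $g_i$ define a point of $[-e^{3\Lambda},e^{3\Lambda}]^{2bM}$. This cube is covered by at most
$$(3e^{8\Lambda})^{2bM}=\exp\big(128\,b\,d^2L^2n^2+O(n)\big)$$
cubes of side $e^{-5\Lambda}$. By Lemma 6,
$$a/b\ge(D+m)/m>128\,d^2L.$$
Hence, for large $n$, two of the polynomials give points in the same small cube. Let $P$ be their difference.

For this $P$, the first $M$ coefficients of each $g_i$ have modulus at most $2e^{-5\Lambda}$. The others have modulus at most $2e^{3\Lambda}$. Thus, for $|t|\le1/e$,
$$|g_i(t)|\le\frac{2e^{-5\Lambda}+2e^{3\Lambda-M}}{1-1/e}\le8e^{-5\Lambda}.$$
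Property 2 of Lemma 6 extends this bound to all $j\in J$, at the cost of a factor independent of $n$. ∎

### 2.3. Forced vanishing

**Lemma 8.** *Let $P$ be as in Lemma 7. For large $n$, each function $P(u_j)$, $j\in J$, vanishes at $z_j$ to order greater than $n$ (possibly identically).*

*Proof.* Suppose that $F=P(u_j)$ has order $\tau\le n$ at $z_j$. Put $c=F^{(\tau)}(z_j)/\tau!\neq0$, where derivatives are taken with respect to $x$.

For a solution $u$ of the adjoint system, with components $u_{i_1},\dots,u_{i_D}$ (repetitions allowed), Leibniz's rule gives
$$\frac{Q^\tau}{\tau!}\frac{d^\tau}{dx^\tau}\big(x^lu_{i_1}\cdots u_{i_D}\big)=\sum_{k_0+\dots+k_D=\tau}\binom l{k_0}x^{l-k_0}Q^{k_0}\prod_{\nu=1}^D(B_{k_\nu}u)_{i_\nu}. \tag{8}$$
The $\nu$-th largest of $k_1,\dots,k_D$ is at most $\tau/\nu$. So the integer
$$\Delta=\prod_{\nu=1}^Dq_{\lfloor\tau/\nu\rfloor}\le e^{\gamma n(1+\log D)}$$
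clears all denominators in (8). The sum has at most $(n+1)^D$ terms. By (4), we obtain
$$c=\frac{\Pi(\alpha_j,\lambda_j)}{\Delta\,Q(\alpha_j)^\tau},$$
where $\Pi\in\mathcal O_K[x,Y]$ has degree $D$ in $Y$. Both $\Pi$ and $\Delta Q^\tau$ have degree at most $(1+\kappa)n$ in $x$. Both have norm at most
$$|\mathcal B|\,(n+1)^{D+1}\,e^{Ln}\,2^n\,e^{\gamma n(2+\log D)}.$$

In particular $c\in E_j$. Bound the numerator and denominator at every place of $E_j$ and apply the product formula. This gives
$$h(c)\le(1+\kappa)nh+D\sum_ih(\lambda_{j,i})+n\big(L+\log2+\gamma(2+\log D)\big)+O(\log n).$$
The term involving $\lambda_j$ does not depend on $n$. By (5), therefore, $h(c)\le2Ln$ for large $n$. Since $c\ne0$ and $[E_j:\mathbb Q]\le d$, Liouville's inequality gives
$$|c|\ge e^{-d\,h(c)}\ge e^{-2\Lambda}.$$

The coefficient of $(t-t_j)^\tau$ in $F\circ\psi$ is $c\,\varphi'(t_j)^\tau$. By (6) its modulus is at least $e^{-3\Lambda}$.

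On the other hand, the disc $|t-t_j|\le e^{-3}$ lies inside $|t|\le1/e$. Cauchy's inequality, Lemma 7 and $L\ge3$ bound the same coefficient by
$$e^{3n-5\Lambda+o(n)}\le e^{-4\Lambda+o(n)}.$$
All these estimates are uniform in $\tau\le n$ and $j\in J$. For large $n$ they are contradictory. ∎

### 2.4. The zero estimate

For $J\subseteq\Sigma$, let $V(J)$ be the image of the evaluation map
$$\mathbb C(x)[Y]_D\to\mathcal M^J,\qquad P\mapsto(P(u_j))_{j\in J}.$$
Put $v(J)=\dim_{\mathbb C(x)}V(J)$. Then $v(\varnothing)=0$ and $v(J)\le\binom{D+m}m$.

**Lemma 9.** *There is a constant $C_0$, depending only on the system and on $D$, with the following property. Let $P\in\mathbb C[x][Y]_D$ have degree at most $n$ in $x$. Put $J'=\{j\in J:P(u_j)=0\}$, and suppose $J'\ne J$. Then there is an integer $\rho$ with $1\le\rho\le v(J)-v(J')$ such that*
$$\sum_{j\in J\setminus J'}\big(\operatorname{ord}_{z_j}P(u_j)-\rho+1\big)\le\rho n+C_0 .$$

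*Proof.* Let $\mathcal F$ be the $\mathbb C$-span of the functions $P(u_j)$, $j\in J$, and all their translates under the deck group of $\widetilde X$. Each translate has the form $P(u)$ for a solution $u$ of the adjoint system. So $\mathcal F$ lies in the $\mathbb C$-span of the coefficients of the form $P(\Phi Y)$, where $\Phi$ is a fundamental matrix. Thus $\rho=\dim\mathcal F$ satisfies $1\le\rho\le\binom{D+m}m$.

Let $W\ne0$ be the Wronskian of a basis of $\mathcal F$. The deck group acts on $W$ by a character. The loops around the points of $S$ form a basis of $H_1(X,\mathbb Z)$. Hence there are complex numbers $\beta_\sigma$ with $0\le\operatorname{Re}\beta_\sigma<1$ such that
$$W_0=W\prod_{\sigma\in S}(x-\sigma)^{-\beta_\sigma}$$
is single-valued and holomorphic on $X$.

The singularities are regular, so the entries of $\Phi$ and their derivatives have at most polynomial growth in sectors of bounded opening. There is therefore a constant $C_1$, depending only on the system and on $D$, with the following property. In such sectors, the elements of $\mathcal F$ and their derivatives of order less than $\rho$ are $O(|x-\sigma|^{-C_1})$ near each $\sigma\in S$, and $O(|x|^{n+C_1})$ near $\infty$.

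It follows that $W_0$ is a rational function. Its poles in $S$ have order at most $\rho C_1+1$, and it is $O(|x|^{\rho(n+C_1)})$ at infinity. So it has at most $\rho n+C_0$ zeros in $X$, counted with multiplicity.

For $j\in J\setminus J'$, the function $P(u_j)$ belongs to some basis of $\mathcal F$. Hence
$$\operatorname{ord}_{\alpha_j}W_0\ge\operatorname{ord}_{z_j}P(u_j)-\rho+1.$$
The $\alpha_j$ are distinct, so summing gives the asserted inequality.

It remains to prove $\rho\le v(J)-v(J')$. The derivation
$$\nabla=\partial_x-\sum_i(A^tY)_i\,\partial_{Y_i}$$
preserves $\mathbb C(x)[Y]_D$ and satisfies $(\nabla P)(u_j)=P(u_j)'$. So the images in $V(J)$ of $P,\nabla P,\dots,\nabla^{\rho-1}P$ lie in the kernel of the surjection $V(J)\to V(J')$.

These images are linearly independent over $\mathbb C(x)$. Otherwise a nonzero differential operator of order less than $\rho$, with rational coefficients, would annihilate every $P(u_j)$, $j\in J$. It would then annihilate all their translates, hence the $\rho$-dimensional space $\mathcal F$. This is impossible. ∎

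### 2.5. Proof of Proposition 5

We prove by induction on $|J|$ that $|J|\le v(J)$ for every $J\subseteq\Sigma$. This is clear for the empty set.

Let $J$ be nonempty, and take $P$ from Lemma 7 with $n$ large. Define $J'$ as in Lemma 9. Property 1 of Lemma 6 shows that $J'\neq J$. Lemmas 8 and 9 give
$$|J\setminus J'|\,(n+2-\rho)\le\rho n+C_0,\qquad \rho\le v(J)-v(J').$$
Both $\rho$ and $C_0$ are bounded independently of $n$. For large $n$ this forces $|J\setminus J'|\le\rho$. By the induction hypothesis,
$$|J|\le\rho+|J'|\le\rho+v(J')\le v(J).$$
Taking $J=\Sigma$ gives $|\Sigma|\le\binom{D+m}m$. ∎

## 3. Proof of Theorem 2

Identify the simply connected domain $\Omega$ with one of its lifts to $\widetilde X$.

**Lemma 10.** *There is a constant $c_0\ge1$, depending only on $\Omega$, with the following property. For $d,h\ge1$, the algebraic points of $\Omega$ of degree at most $d$ and height at most $h$ lie in the cores of at most $c_0\log(2dh)$ charts. Each of these charts satisfies $|\varphi|\le e^{c_0dh}$ and $|\varphi'|\ge e^{-c_0dh}$ on $|t|\le1$.*

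*Proof.* By Liouville's inequality, each such point satisfies
$$|\alpha|\le e^{c_1dh},\qquad|\alpha-\sigma|\ge e^{-c_1dh}\quad(\sigma\in S), \tag{9}$$
where $c_1$ depends only on $S$.

Fix a sufficiently large $w_0\ge160\pi$. Consider the part of $\Omega$ where $|x|\le e^{w_0}$ and $|x-\sigma|\ge e^{-w_0}$ for all $\sigma\in S$. It is relatively compact in $\widetilde X$. So it is covered by the cores of finitely many fixed charts with $\varphi(t)=x_0+\varepsilon t$.

The rest of $\Omega$ has finitely many components. On each of them we can write
$$x=\sigma+e^{-w}\quad\text{or}\quad x=e^{w},\qquad \operatorname{Re}w>w_0,\quad|\operatorname{Im}w|\le4\pi.$$
Since $w_0$ is large, the same formula maps the half-plane $\operatorname{Re}w>w_0/4$ into $X$. This map lifts to $\widetilde X$ compatibly with the given component.

Put $w_i=(11/10)^iw_0$ for $i\ge0$, and define charts by $w=w_i(1+t/2)$. If $w_i\le\operatorname{Re}w\le w_{i+1}$ and $|\operatorname{Im}w|\le4\pi$, then
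$$|w-w_i|\le w_i/10+4\pi\le w_i/8.$$
So the corresponding point lies in the core of the $i$-th chart.

By (9), only the charts with $w_i\le c_1dh$ are needed, and there are $O(\log 2dh)$ of them. On these charts $|\varphi|\le\max_{\sigma}|\sigma|+e^{3w_i/2}$ and $|\varphi'|\ge e^{-3w_i/2}$. ∎

Now take
$$L=32c_0\big(\kappa h+\gamma\log(2\gamma md)\big).$$
The charts of Lemma 10 then satisfy (6).

To check (5), note that $D\le129\,md^2L$ and $\gamma\log L\le L/2+\gamma\log(2\gamma)$. The right side of (5) is therefore at most
$$\frac L2+2\kappa h+5\gamma+\gamma\log(258\,\gamma md^2)\le\frac L2+2\kappa h+16\gamma\log(2\gamma md)\le L.$$

Apply Proposition 5 in each chart. The number of $d$-exceptional points of height at most $h$ in $\Omega$ is at most
$$\Big(C_\Omega\,d^2\big(\kappa h+\gamma\log(2\gamma md)\big)\Big)^m\log(2dh), \tag{10}$$
where $C_\Omega$ depends only on $\Omega$. This proves Theorem 2. ∎

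## 4. Proof of Theorem 1

Take $K=\mathbb Q$, $m=s$ and $Q=x(1-x)$. Let $\Omega$ be the plane cut vertically downwards from $0$ and from $1$. Put
$$f=(1,\mathrm{Li}_1,\dots,\mathrm{Li}_s),$$
continued to $\Omega$ from the upper half-plane. Then $f_0'=0$, $f_1'=f_0/(1-x)$, and $f_i'=f_{i-1}/x$ for $2\le i\le s$. The matrix of this system has simple poles and is $O(1/x)$ at infinity, so the singularities are regular. The adjoint system is
$$u_0'=-\frac{u_1}{1-x},\qquad u_i'=-\frac{u_{i+1}}x\quad(1\le i<s),\qquad u_s'=0.$$

**The bounds (4).** Define rational numbers $e_{k,l}$ by
$$\frac{(-\log(1+y))^l}{l!}=\sum_{k\ge0}e_{k,l}\,y^k.$$
For $l\ge1$ we have
$$|e_{k,l}|=\sum_{0<k_1<\dots<k_l=k}\frac1{k_1\cdots k_l}.$$
Hence $\operatorname{lcm}(1,\dots,k)^l\,e_{k,l}$ is an integer. Also $\sum_{l\geq 0}|e_{k,l}|=1$, since this sum is the coefficient of $y^k$ in $\exp(-\log(1-y))$.

For $i\ge1$, the adjoint equations give
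$$u_i(x+z)=\sum_{l=0}^{s-i}u_{i+l}(x)\frac{(-\log(1+z/x))^l}{l!}.$$
Expand in $z$ and use the equation for $u_0$. For $k\ge1$ this yields
$$(B_kY)_i=(1-x)^k\sum_{l=0}^{s-i}e_{k,l}Y_{i+l}\qquad(i\ge1),$$
$$(B_kY)_0=-\frac1k\sum_{j=0}^{k-1}x^{k-j}(1-x)^j\sum_{l=0}^{s-1}e_{j,l}Y_{1+l}.$$
These forms have degree at most $k$ in $x$ and norm at most $2^k$. Their denominators divide $q_k=\operatorname{lcm}(1,\dots,k)^s$, and $q_k\le4^{sk}$ by the standard Chebyshev-type bound. So (4) holds with $\kappa=2$ and $\gamma=2s$.

**There is no nonzero functional relation.** Suppose $a_0+\sum_{l=1}^sa_l\,\mathrm{Li}_l=0$ with algebraic functions $a_l$. Continue this identity within $\Omega$ to a point near $1$. Choose $N\ge1$ such that $N$ small circuits around $1$ return every $a_l$ to its initial branch. These circuits replace $\mathrm{Li}_l$ by
$$\mathrm{Li}_l-2\pi iN\,\frac{(\log x)^{l-1}}{(l-1)!}.$$
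Subtracting the two identities gives
$$\sum_{l=1}^sa_l\frac{(\log x)^{l-1}}{(l-1)!}=0.$$
Since $\log x$ is a transcendental function, $a_1=\dots=a_s=0$. Then $a_0=0$ as well.

Thus every $r$ counted in Theorem 1 is $d$-exceptional. Apply (10) with $h=\log H$, and note that
$$2h+2s\log(4s^2d)\le4\big(h+s\log(2sd)\big).$$
The domain $\Omega$ does not depend on $s$, so the resulting constant is absolute. ∎

## 5. Proofs of the corollaries

**Proof of Corollary 3.** Extend $F_1,\dots,F_k$ to a $\mathbf k$-basis $(f_i)_{i\in T}$ of the span of the components of $f$. Write
$$f_l=\sum_{i\in T}b_{li}f_i\qquad(l\notin T),\qquad b_{li}\in\mathbf k.$$
The algebraic functions $b_{li}$ have finitely many poles in $\Omega$. Let $\alpha\in\Omega$ be any other point.

By linear disjointness, the $f_i$ with $i\in T$ remain linearly independent over the germs of algebraic functions at $\alpha$. So if $a$ is a vector of such germs, holomorphic at $\alpha$, with $a\cdot f=0$, then
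$$a_i=-\sum_{l\notin T}a_lb_{li}\qquad(i\in T).$$
If moreover $a_l(\alpha)=0$ for all $l\notin T$, it follows that $a(\alpha)=0$.

Hence no nonzero relation among $F_1(\alpha),\dots,F_k(\alpha)$ is functional. Apart from finitely many points, every point counted in the corollary is therefore $d[K:\mathbb Q]$-exceptional, and Theorem 2 applies.

For the last assertion, take $f=(1,F,F',\dots,F^{(\mu-1)})$. By (G1) and (G3), this solves a $G$-system of rank $\mu+1$. Since $F$ is transcendental, the functions $1$ and $F$ are linearly independent over the algebraic functions. Apply the first assertion with $d=1$ and $h=\log H$. ∎

**Proof of Corollary 4.** Put
$$\mathbf p(x)=\big(\mathbf K(x),\mathbf E(x),\mathbf K(1-x),\mathbf E(1-x)\big).$$
These functions generate the Picard–Vessiot field of the hypergeometric equation with parameters $(\tfrac12,\tfrac12;1)$. Its differential Galois group is classically $\mathrm{SL}_2$. So they have transcendence degree $3$ over $\mathbb C(x)$.

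Legendre's relation states that $\mathcal L(\mathbf p)=\pi/2$, where
$$\mathcal L=X_2X_3+X_1X_4-X_1X_3.$$
The polynomial $\mathcal L-\pi/2$ is absolutely irreducible. It therefore generates the ideal of relations of $\mathbf p$ over any field of algebraic functions.

The pair $\frac2\pi(\mathbf K,\mathbf E)$ consists of $G$-functions that are linearly independent over $\mathbb C(x)$. It solves a system of rank two over $\mathbb Q(x)$ with poles at $0$ and $1$. By (G3) this is a $G$-system, and so is its pullback under $x\mapsto1-x$. By (G1), the monomials of degree at most $\delta$ in $\mathbf p$ form a solution $f$ of a $G$-system over $\mathbb Q(x)$.

Let $P\in\mathbb Q[X_1,\dots,X_4]$ be nonzero of degree at most $\delta$, with $P(\mathbf p(r))=0$. Suppose its coefficient vector were a functional relation at $r$. Then $P$ would be the value at $x=r$ of a holomorphic family of polynomials vanishing on the fixed quadric $\mathcal L=\pi/2$. Hence $\mathcal L-\pi/2$ would divide $P$.

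Since $\pi$ is transcendental, applying automorphisms of $\mathbb C$ shows that $\mathcal L-c$ would divide $P$ for every transcendental $c$. This is impossible. So $r$ is $1$-exceptional, and Theorem 2 gives the result. ∎
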